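\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\II}{\mathrm{II}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Error bounds for mean curvature flow]{Error bounds for monotone schemes for mean curvature flow past singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove error bounds for monotone geometric schemes for the level set equation of mean curvature flow. The schemes include median filters and thresholding schemes with radial kernels in any dimension, and the Kohn--Serfaty game in the plane. For Lipschitz data and compact stencils, the error after $n$ steps of length $h$ is at most $C\sqrt h\log(n+1)$. The exponent $1/2$ is optimal. Nothing is assumed about the flow, which may develop singularities or fatten. For the Gaussian scheme of Merriman, Bence and Osher we show that the worst case error is exactly of order $\sqrt{h\log(n+1)}$.
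\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the rate of convergence of monotone schemes for the level set equation of mean curvature flow,
\begin{equation}\label{MCF}
u_t=\Delta u-\frac{D^2u\,Du\cdot Du}{|Du|^2}\quad\text{in }\R^N\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
where $N\ge2$. The schemes have time step $h>0$ and take the form
\begin{equation}\label{scheme}
u_h^{n+1}=T_hu_h^n,\qquad u_h^0=u_0,\qquad T_h\phi(x)=m\big(\phi(x+\sqrt h\,\cdot)\big),
\end{equation}
where the functional $m$ is monotone and commutes with relabeling of the level sets. Precise hypotheses are listed in Section \ref{sec:prelim}. Equation \eqref{MCF} is degenerate, and it is singular where $Du=0$. Its viscosity solution \cite{ES,CGG} defines motion by mean curvature for all times, through pinching and other changes of topology.

Several standard methods are of the form \eqref{scheme}. If $m$ is the median with respect to a Gaussian, every level set moves by the thresholding scheme of Merriman, Bence and Osher (MBO) \cite{MBO}. Medians over balls and spheres give the median filters of image processing, see also \cite{Ob}. A min-max over segments in the plane gives the game of Kohn and Serfaty \cite{KS}, which is closely related to the scheme in \cite{CDK}.

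Convergence of such schemes is well known \cite{Ev,BG,IPS,KS}, but the proofs are qualitative. The error bounds that we know of require a smooth flow. K.~Ishii \cite{Is} obtained the optimal order $h$ for the MBO scheme before the first singular time, and \cite{KS} contains a bound of order $\sqrt h$ for the exit time from a smooth, strictly convex planar domain. Past singularities there are estimates for approximations of a different kind: the difference scheme of Crandall and Lions \cite{De}, the regularized equation on which it is based \cite{De,Mi}, and the Allen--Cahn equation \cite{ADM}. The general error theories of \cite{Kr,BJ} and \cite{CS} need convexity and uniform ellipticity respectively, and \eqref{MCF} has neither. To our knowledge, it has remained open at which rate the schemes \eqref{scheme} converge when the flow is not smooth.

We determine the exponent. For schemes with a compact stencil we prove that
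\begin{equation}\label{main}
|u(\cdot,nh)-u^n_h|_0\le C[u_0]_1\sqrt h\,\log(n+1),
\end{equation}
where $C$ depends only on $N$ and $m$. In all our examples the error can be as large as $c\sqrt h$, so only the logarithm is left undecided. For the MBO scheme we prove the bound $C[u_0]_1\sqrt{h\log(n+1)}$ and a matching lower bound.

The starting point is the work of Camilli and Jakobsen \cite{CJ} on control (semi-Lagrangian) schemes for Bellman equations. Such a scheme is an infimum of linear averages. They double the variables directly in the scheme, and then use Krylov's observation \cite{Kr} that convexity allows subsolutions to be mollified. The scheme \eqref{scheme} is not convex. We show, however, by a discrete doubling argument, that a decaying exponential of the distance to a numerical level set is a subsolution of a control scheme whose controls are hyperplanes. This function can therefore be mollified.

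In \cite{CJ} the consistency error is then estimated pointwise, and the outcome is the rate $1/4$. To reach $1/2$ we write this error as a tangential divergence and integrate it over the level sets of $u$. What remains is absorbed by two quadratic terms, the variance of one step of the scheme and the squared curvature of the level sets.

Some further ideas are borrowed. Hyperplanes appear as controls in the stochastic representations of \eqref{MCF} in \cite{BCQ,ST}. Ilmanen \cite{Il} proved inclusion theorems by integrating a function of the distance against a moving area measure. Our integral estimate rests on the evolution equations of Ecker and Huisken \cite{EH}. The MBO scheme needs a separate and much shorter argument, which is the distance function method of \cite{ESS}. That method was used to prove convergence of the MBO scheme in \cite{GIO}.

The plan of the paper is the following. Section \ref{sec:prelim} contains the assumptions, the examples and known facts about \eqref{MCF}. In Section \ref{sec:constr} we find the control scheme and construct a smooth weight from its subsolution. The error bounds are proved in Section \ref{sec:conv}. The appendix contains the proof of the integral estimate for \eqref{MCF}.

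\subsection*{Notation}
We write $|\phi|_0$ for the supremum norm, $[\phi]_1$ for the Lipschitz constant, and $|\phi|_1=|\phi|_0+[\phi]_1$. The closed ball with radius $d$ and center $0$ is $B_d$. For a unit vector $\nu$, $P_\nu=I-\nu\otimes\nu$ is the projection onto $\nu^\perp$. The symbol $D$ refers to derivatives in $x$. The distance to the empty set is $+\infty$.

\section{Preliminaries}\label{sec:prelim}
We first list the hypotheses and what is needed from the theory of \eqref{MCF}. Then we check the hypotheses for the examples.

\subsection{Assumptions, examples, well-posedness}
Let $\Lambda\ge1$ and $m:C(B_\Lambda)\to\R$.
\begin{itemize}
\item[(A1)] The function $u_0$ is bounded and Lipschitz continuous.
\item[(S1)] \emph{(Monotonicity)} If $\phi\le\psi$, then $m(\phi)\le m(\psi)$.
\item[(S2)] \emph{(Relabeling)} $m(\vartheta\circ\phi)=\vartheta(m(\phi))$ for all continuous nondecreasing $\vartheta:\R\to\R$.
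\item[(S3)] \emph{(Consistency)} There is a probability measure $\kappa$ on $\R^{N-1}$ which is invariant under orthogonal maps, is supported in $\{|z|\le\Lambda\}$, and has covariance $2I$. Let $\kappa_\nu$ denote its copy on $\nu^\perp$. For every $\eta>0$ there is $\lambda>0$ such that
\[
\Big|m\big(\nu\cdot z+g(P_\nu z)\big)-\int g\,d\kappa_\nu\Big|\le\eta\int g^2\,d\kappa_\nu
\]
for all unit vectors $\nu$ and all $g:\nu^\perp\cap B_\Lambda\to\R$ with $|g|_1\le\lambda$.
\end{itemize}
Assumption (S3) says that nearly flat graphs move by a linear scheme for the heat equation. With $g=0$ it gives $m(\nu\cdot z)=0$. By (S1) and (S2), $T_h$ is nonexpansive for $|\cdot|_0$ and does not increase Lipschitz constants.

\begin{ex}[Median filters and thresholding]\label{ex:med}
Let $K$ be a rotation invariant probability measure on $\R^N$ with compact support. Assume that near the origin $K$ either vanishes or has a positive $C^2$ density. Set
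\begin{equation}\label{median}
m(\phi)=\min\{c:K(\phi\le c)\ge\tfrac12\}.
\end{equation}
Then each sublevel set is updated by convolving its indicator with the rescaled $K$ and thresholding at $1/2$.

Let $\sigma_\ell$ and $\sigma'_\ell$ be the uniform probabilities on the spheres of radius $\ell$ in $\R^N$ and $\R^{N-1}$, and write $K=\int\sigma_\ell\,\mu(d\ell)$. We take $\kappa$ to be the normalization of
\[
\tilde\kappa=c_N\int\ell^{-1}\sigma'_\ell\,\mu(d\ell),\qquad c_N=|\Sp^{N-2}|/|\Sp^{N-1}|.
\]
Where $K$ has a continuous density, $\tilde\kappa$ has the restriction of this density to a hyperplane. We dilate $K$ so that $\kappa$ has covariance $2I$. For a sphere this gives the radius $\sqrt{2(N-1)}$, and for a ball the radius $\sqrt{2(N+1)}$.
\end{ex}

\begin{ex}[The Kohn--Serfaty game]\label{ex:KS}
Here $N=2$, $\kappa=\frac12(\delta_{\sqrt2}+\delta_{-\sqrt2})$, and
\[
m(\phi)=\min_{|w|=1}\max\{\phi(\sqrt2w),\phi(-\sqrt2w)\}.
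\]
\end{ex}

The following facts are standard, see \cite{ES,CGG,Gi}. Part (ii) is comparison with shrinking spheres, and part (iv) is from Section 4 of \cite{ES}.

\begin{thm}\label{WP}
Assume (A1).

(i) Equation \eqref{MCF} has a unique bounded, uniformly continuous viscosity solution $u$, and $[u(\cdot,t)]_1\le[u_0]_1$. If initial data converge locally uniformly with bounded $|\cdot|_1$ norms, then the solutions converge locally uniformly.

(ii) If $u(\cdot,s)\le a$ in $x+B_d$ and $0\le 2N(t-s)\le d^2$, then $u(x,t)\le a$.

(iii) The indicator of $\{u\ge a\}$ is a viscosity subsolution. That is, let $\varphi$ be smooth, and suppose that its restriction to $\{u\ge a\}$ has a local minimum at a point with $t>0$. Then at that point $\varphi_t\le\tr[P_\nu D^2\varphi]$ for some unit vector $\nu$ with $P_\nu D\varphi=0$.

(iv) Let $u_0$ be smooth and constant outside a ball. Then $u$ equals the same constant outside that ball. For $\varepsilon\in(0,1)$ the problem
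\[
u^\varepsilon_t=\Delta u^\varepsilon-\frac{D^2u^\varepsilon Du^\varepsilon\cdot Du^\varepsilon}{\varepsilon^2+|Du^\varepsilon|^2},\qquad u^\varepsilon(\cdot,0)=u_0,
\]
has a smooth bounded solution with $|Du^\varepsilon|\le[u_0]_1$, and $u^\varepsilon\to u$ locally uniformly as $\varepsilon\to0$.
\end{thm}

\subsection{Consistency of the examples}

\begin{lem}
Examples \ref{ex:med} and \ref{ex:KS} satisfy (S1)--(S3).
\end{lem}

\begin{proof}
Only (S3) needs proof. Consider Example \ref{ex:med}. Let $\phi(z)=\nu\cdot z+g(P_\nu z)$ with $|g|_1\le\lambda$ small, and identify $\nu^\perp$ with $\R^{N-1}$. We claim that $K(\phi=0)=0$ and
\begin{equation}\label{mass}
\Big|K(\phi\le0)-\tfrac12K(\R^N)+\int g\,d\tilde\kappa\Big|\le C\lambda\int g^2\,d\tilde\kappa .
\end{equation}
The expression inside the absolute value is linear in $K$. With a smooth radial cut-off we split $K$ into a mixture of measures $\sigma_\ell$ with $\ell\ge\ell_0>0$ and, possibly, a $C^2$ density $K_1$ supported in a ball on which the density of $K$ is bounded below.

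On the sphere of radius $\ell$ write $z=\sqrt{\ell^2-s^2}\,\theta+s\nu$ with $\theta\in\nu^\perp$, $|\theta|=1$. Under $\sigma_\ell$, the direction $\theta$ is uniform and independent of $s$, and $s$ has density $c_N\ell^{-1}(1-s^2/\ell^2)^{(N-3)/2}$. For fixed $\theta$, the function $\phi$ has the sign of $s$ when $|s|>\lambda$, and it is strictly increasing for $|s|\le\lambda$. Its only zero $s(\theta)$ satisfies $|s(\theta)+g(\ell\theta)|\le\lambda s(\theta)^2/\ell$, so $|s(\theta)|\le2|g(\ell\theta)|$. Integrating the density up to $s(\theta)$ gives \eqref{mass} for $\sigma_\ell$, uniformly in $\ell\ge\ell_0$.

The density $K_1(z'+s\nu)$ is even in $s$ for $z'\in\nu^\perp$. Hence
\[
\int_0^{-g(z')}K_1(z'+s\nu)\,ds=-g(z')K_1(z')+O(|g(z')|^3).
\]
The remainder vanishes outside the ball chosen above, and in that ball the density of $\tilde\kappa$ is bounded below. The claim follows.

Now let $c=m(\phi)$ and $\bar g=\int g\,d\kappa$. Then $|c|\le\lambda$ by monotonicity, and $K(\phi\le c)=\frac12$. Applying \eqref{mass} to $g-c$ we find
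\[
|\bar g-c|\le C\lambda\int(g-c)^2d\kappa\le C\lambda\Big(\int g^2d\kappa+|\bar g-c|^2\Big).
\]
Since $|\bar g-c|\le2\lambda$, the last term can be absorbed, and (S3) follows.

In Example \ref{ex:KS}, the sets $\{\phi\le c\}$ with $|c|\le2\lambda$ meet the circle of radius $\sqrt2$ in closed arcs. A closed arc contains two antipodal points if and only if it covers at least half of the circle. So $m(\phi)$ equals the median over the circle, which we have just treated.
\end{proof}

\section{Construction of the weight}\label{sec:constr}
Throughout this section (S1)--(S3) hold and $h=1$. Given $v_0\in C(\R^N)$, we set
\[
v_j=T_1^jv_0,\qquad E_j=\{v_j\le0\},\qquad\rho_j=\dist(\cdot,E_j).
\]

\subsection{The control scheme}
Define the linear averages
\[
\A_\nu\phi(x)=\int\phi(x+z)\,\kappa_\nu(dz).
\]
The operator $\inf_\nu\A_\nu$ is the dynamic programming operator of a random walk whose controller picks the hyperplane of the next step. In Example \ref{ex:KS} it is the diffusion part of the scheme of \cite{CJ}, with a diffusion vector of length $\sqrt2$ as the control.

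\begin{prop}\label{control}
(i) $\rho_j\le\rho_{j+1}+\Lambda$.

(ii) For every $b\ge1$ there is a number $R(b)$, depending only on $b$, $N$ and $m$, such that
\begin{equation}\label{sub}
e^{-\rho_{j+1}/b}\le\inf_{|\nu|=1}\A_\nu e^{-\rho_j/b}\qquad\text{on the set }\{\rho_{j+1}\ge R(b)\}.
\end{equation}
\end{prop}

\begin{proof}
There is nothing to prove if $E_{j+1}$ is empty. Otherwise take a point of $E_{j+1}$, move it to the origin, and put $E'=E_j\cap B_\Lambda$. For $\phi\in C(B_\Lambda)$ we have
\begin{equation}\label{test}
\phi\le0\text{ on }E'\quad\Longrightarrow\quad m(\phi)\le0.
\end{equation}
Indeed, for $\eta>0$ compactness gives $L\ge0$ with $\phi\le\eta+Lv_j^+$ on $B_\Lambda$. Then $m(\phi)\le\eta+Lv_{j+1}(0)^+=\eta$ by (S1) and (S2). Since $m(1)=1$, \eqref{test} shows that $E'$ is not empty. This proves (i).

For (ii), let the origin be a point of $E_{j+1}$ nearest to $x$. Write $x=dp$ with $|p|=1$ and $d=\rho_{j+1}(x)$, which we take to be large. Fix $\nu$, with its sign chosen so that $c:=p\cdot\nu\ge0$, and set
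\[
\psi(z)=\dist(x+z,E')-d,\qquad z\in\nu^\perp\cap B_\Lambda .
\]
Since $E'\subset E_j$, it is enough to show that $\int e^{-\psi/b}d\kappa_\nu\ge1$. A step $z$ from $x$ and a step $y\in E'$ from the origin are coupled through the elementary inequality
\begin{equation}\label{double}
0\le|x+z-y|-d-p\cdot(z-y)\le\frac{|z-y|^2}{2d}.
\end{equation}

Let $s^*=\max_{y\in E'}p\cdot y$ and $\alpha=|P_\nu p|$. Taking $\phi(y)=p\cdot y-s^*$ in \eqref{test} gives $s^*\ge0$. By \eqref{double},
\begin{equation}\label{psi}
0\le\psi(z)-p\cdot z+s^*\le2\Lambda^2/d.
\end{equation}
As $\kappa_\nu$ is even and has covariance $2P_\nu$,
\[
\int e^{-\psi/b}d\kappa_\nu\ge e^{(s^*-2\Lambda^2/d)/b}\,(1+\alpha^2/b^2).
\]
So we are done unless $s^*\le2\Lambda^2/d$ and $\alpha^2\le b^2(e^{2\Lambda^2/(bd)}-1)$.

In this remaining case $|\psi|_1\to0$ uniformly as $d\to\infty$. For $|\psi|_0$ this follows from \eqref{psi}. For $[\psi]_1$, note that $\psi+d$ is the minimum of the functions $z\mapsto|x+z-y|$, whose gradients along $\nu^\perp$ are at most $\alpha+C/d$. We may thus assume that $c\ge\frac12$ and $|\psi|\le1$. Put
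\[
g=\frac1c\Big(\psi-\frac{\psi^2}{8b}\Big),\qquad\pi(s)=cs-\frac{s^2}{2d}.
\]
Then $|g|\le4|\psi|$ and $|g|_1\to0$. For large $d$, the function $\pi$ is strictly increasing on $[-\Lambda,\Lambda]$ and
\[
\pi(-g)=-\psi+\frac{\psi^2}{8b}-\frac{g^2}{2d}\ge-\psi .
\]
If $y=z+s\nu\in E'$ with $z\in\nu^\perp$, then \eqref{double} gives $\pi(s)\le-\psi(z)$, and hence $s\le-g(z)$. In other words, $\nu\cdot y+g(P_\nu y)\le0$ on $E'$. By \eqref{test} and (S3) with $\eta=1/(128b)$, we get $\int g\,d\kappa_\nu\le\eta\int g^2d\kappa_\nu$ for large $d$. Therefore
\[
\int\psi\,d\kappa_\nu\le\frac1{4b}\int\psi^2d\kappa_\nu .
\]
Since $e^{-s}\ge1-s+s^2/4$ for $|s|\le1$, we conclude that $\int e^{-\psi/b}d\kappa_\nu\ge1$.
\end{proof}

\subsection{Regularization}
The next result specifies which weights can be paired with solutions of \eqref{MCF}. Let $\gamma\in(0,1]$, and let $Z(x,t)>0$ and $F(x,t,\nu)\in\R^N$ be smooth functions, where $\nu\in\Sp^{N-1}$. Define
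\[
\Q_\gamma[Z,F]=Z_t-\tr\big[P_\nu(D^2Z+DF)\big]+2\gamma\frac{|P_\nu DZ|^2}{Z}+\frac N\gamma\,\frac{(|F|+|\partial_\nu F|)^2}{Z}.
\]
Here $DF$ is taken at fixed $\nu$, and $|\partial_\nu F|$ is the Hilbert--Schmidt norm of the differential of $\nu\mapsto F(x,t,\nu)$.

\begin{prop}\label{energy}
Let $u_0$ be smooth with $[u_0]_1\le1$, and equal to a constant outside a ball. Let $\zeta\in C^\infty(\R;[0,1])$ vanish near that constant. Assume that
\[
\Q_\gamma[Z,F]\le c_0Z+\Theta\qquad\text{for all }x,\ t\ge0,\ \nu,
\]
with a constant $c_0\ge0$ and a continuous function $\Theta(x,t)\ge0$. Then the solution $u$ of \eqref{MCF} satisfies, for all $t\ge0$,
\[
\int\big(\zeta(u)^2|Du|^{1+\gamma}Z\big)(x,t)\,dx\le e^{c_0t}\Big(\int\zeta(u_0)^2Z(x,0)\,dx+\int_0^t\!\!\int\zeta(u)^2\Theta\,dx\,ds\Big).
\]
\end{prop}

The proof is in the appendix. We now build such a weight from Proposition \ref{control}.

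Fix $n\ge1$ and $\beta\ge\Lambda$. Redefine $E_j=\emptyset$ for $j>n$, and let $E_j=\{\rho_0\le\Lambda|j|\}$ for $j<0$. Then Proposition \ref{control} (i) holds for all $j\in\mathbb Z$. The inequality in \eqref{sub} holds in all of $\R^N$ for $j\ge n$. It also does so for $j<0$, because then $\rho_j(x+z)\le\rho_{j+1}(x)$ when $|z|\le\Lambda$. For $t\in\R$ set
\[
V(x,t)=e^{-\rho_{\lfloor t\rfloor}(x)/\beta},\qquad\tau V(x,t)=V(x,t+1),
\]
and define a source and a gain by
\[
S_\nu=\big(\tau V-(\A_\nu\sqrt V)^2\big)^+,\qquad G_\nu=\A_\nu V-\min\{\tau V,(\A_\nu\sqrt V)^2\}.
\]
Let $R=R(2\beta)$, and let $S$ be the indicator of $\{(x,t):0\le t<n,\ \rho_{\lfloor t\rfloor+1}(x)<R\}$. The definitions and Proposition \ref{control} with $b=2\beta$ give
\begin{gather}
\tau V=\A_\nu V-G_\nu+S_\nu,\label{eqV}\\
0\le\A_\nu V-(\A_\nu\sqrt V)^2\le G_\nu\le3V,\qquad0\le S_\nu\le\min\{3V,S\}.\label{GS}
\end{gather}

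For $r\ge\Lambda$, let $\omega$ be the probability density on $\R^{N+1}$ proportional to $\exp(-\sqrt{1+|y|^2/r^2})$, where $y=(x,t)$. Its gradient is bounded by $\omega/r$. Let $\omega_J$ be the convolution of $J$ copies of $\omega$, where $J=4+\lceil\log(n+1)\rceil$. We write $\av\phi=\omega_J*\phi$ and put
\[
W=\av V,\qquad Z(x,t)=\int_0^1W(x,t+s)\,ds .
\]

\begin{prop}\label{weight}
There is $r\ge\Lambda$, depending only on $N$ and $\Lambda$, with the following property. If $E_0\ne\emptyset$, then there is a smooth $F$ such that
\[
\Q_{1/r}[Z,F]\le4^{-J}Z+2\av S\qquad\text{for all }x,t,\nu .
\]
\end{prop}

\begin{proof}
In this proof $C$ depends only on $N$ and $\Lambda$. Fix $\nu$, write $P=P_\nu$, and set
\[
M=\av{G_\nu}+\av{S_\nu}+4^{-J}Z .
\]
We have $\omega_J(y+a)\le e^{|a|/r}\omega_J(y)$. Hence $W$ and $Z$ are comparable, and $W$, $Z$, $M$ change by at most a factor $3$ under space-time shifts of length at most $\Lambda$. By \eqref{GS}, $M\le CZ$.

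\emph{Step 1: The gain controls tangential derivatives.} Let $\ch(t)\in[0,1]$ be measurable, and let $Y=PD\av{\chi V}$. We claim that for large $r$,
\begin{equation}\label{tang}
|D^iY|\le Cr^{-i}\sqrt{MZ},\qquad i=0,1,2 .
\end{equation}
Let $X(x,t)=\frac12\int zV(x+z,t)\,\kappa_\nu(dz)$. Since $\kappa_\nu$ has mean zero, we may subtract $(\A_\nu\sqrt V)^2(x,t)$ from $V(x+z,t)$ in this integral. Factoring the difference of squares and using \eqref{GS} and the Cauchy--Schwarz inequality, we get $|X|\le C\sqrt{G_\nu V}$. Thus $\av{|X|}\le C\sqrt{MZ}$.

By the fundamental theorem of calculus and $\int z\otimes z\,d\kappa_\nu=2P$, we have $Y=\av{\chi X}+\mathcal RY$, where
\[
\mathcal RY(x)=\frac12\int\!\!\int_0^1(z\otimes z)\big(Y(x)-Y(x+sz)\big)\,ds\,\kappa_\nu(dz).
\]
Iteration yields
\[
Y=\sum_{k=0}^{J-3}\mathcal R^k\av{\chi X}+\mathcal R^{J-2}\av{\chi PDV}.
\]
The operator $\mathcal R$ is a convolution. The matrix valued kernel $\mathcal R\omega$ has operator norm at most $(N-1)(e^{\Lambda/r}-1)\omega$, which is at most $\omega/2$ for large $r$. In $D^iY$ we let each $\mathcal R$ and each derivative act on its own factor of $\omega_J$. Since $|DV|\le V$, this gives
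\[
|D^iY|\le Cr^{-i}\big(\av{|X|}+2^{-J}W\big),
\]
and \eqref{tang} follows. By the remark on shifts, the left side of \eqref{tang} may be evaluated at any point within distance $\Lambda$ of $(x,t)$. In particular,
\begin{equation}\label{PDZ}
|PDZ|\le C\sqrt{MZ}.
\end{equation}

\emph{Step 2: The consistency error is a divergence.} Let $F=F_1+F_2$, where
\[
F_1=\int\!\!\int_0^1\frac{(1-s)^2}2\,z\,D^2W(x+sz,t)[z,z]\,ds\,\kappa_\nu(dz),\qquad F_2=D(W-Z).
\]
By Taylor's formula,
\[
F_1=\int\!\!\int_0^1zW(x+sz,t)\,ds\,\kappa_\nu(dz)-PDW.
\]
As $PF_1=F_1$, it follows that $\tr[PDF_1]=\operatorname{div}F_1=\A_\nu W-W-\tr[PD^2W]$. Moreover $Z_t=\av{\tau V}-W$. Hence \eqref{eqV} gives
\begin{equation}\label{exact}
Z_t-\tr\big[P(D^2Z+DF)\big]=-\av{G_\nu}+\av{S_\nu}.
\end{equation}

\emph{Step 3: The size of $F$.} For a rotation $O$, the value of $F_1$ at $O\nu$ is obtained by replacing $z$ with $Oz$ in the integrand. So $F_1$ is smooth in $\nu$. Differentiating at $O=I$ along a skew matrix $\Omega$ turns $z\,D^2W[z,z]$ into
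\[
\Omega z\,D^2W[z,z]+2z\,D^2W[\Omega z,z]+sz\,D^3W[\Omega z,z,z].
\]
Because $z\in\nu^\perp$, each of these terms, and the integrand of $F_1$ itself, is a first or second derivative of $PDW$ with bounded coefficients. By \eqref{tang} with $\chi=1$,
\[
|F_1|+|\partial_\nu F_1|\le Cr^{-1}\sqrt{MZ}.
\]

The field $F_2$ does not depend on $\nu$. Take $\chi(t)=t-\lfloor t\rfloor$. Then $\int_0^1V(\cdot,t+s)\,ds=V+\chi(\tau V-V)$, and \eqref{eqV} gives
\[
Z-W=\A_\nu\av{\chi V}-\av{\chi V}-\av{\chi G_\nu}+\av{\chi S_\nu}.
\]
The gradient of the first difference on the right is an average of terms $DY$, so \eqref{tang} applies to it. The gradient of the last two terms is at most $M/r$. Hence $|F_2|\le Cr^{-1}\sqrt{MZ}$.

\emph{Step 4: Conclusion.} By \eqref{PDZ}, \eqref{exact} and Step 3,
\[
\Q_{1/r}[Z,F]\le-\av{G_\nu}+\av{S_\nu}+\frac CrM .
\]
It remains to take $r\ge C$ and to recall that $S_\nu\le S$.
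\end{proof}

\begin{rem}
The gain only controls differences across the stencil. In Example \ref{ex:KS} these vanish on oscillations of period $2\sqrt2$. The repeated convolution reduces such oscillations to the relative size $2^{-J}$, which is harmless over $n$ steps.
\end{rem}

\section{Convergence estimates}\label{sec:conv}
We treat compact stencils first, together with their discretization in space, and then the Gaussian kernel.

\begin{thm}[Compact stencil]\label{thm:main}
Assume (A1) and (S1)--(S3). Let $u$ solve \eqref{MCF} and let $u_h^n$ be given by \eqref{scheme}. Then for all $h>0$ and $n\ge1$,
\[
|u(\cdot,nh)-u^n_h|_0\le C[u_0]_1\sqrt h\,\log(n+1),
\]
where $C$ depends only on $N$ and $m$.
\end{thm}

\begin{proof}
\emph{Step 1: Reductions.} By scaling we may take $h=1$ and $[u_0]_1=1$. The functional $\phi\mapsto-m(-\phi)$ also satisfies (S1)--(S3), and $-u$ solves \eqref{MCF} with data $-u_0$. So an upper bound for $u(\cdot,n)-T_1^nu_0$ suffices. After a translation and the addition of a constant, we must show that
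\[
T_1^nu_0(0)=0\quad\Longrightarrow\quad u(0,n)\le C\log(n+1).
\]

Apply Section \ref{sec:constr} to $v_0=\max\{u_0,|x|-\Lambda n\}$. The value $v_n(0)$ depends only on $v_0$ in $B_{\Lambda n}$, where $v_0\le u_0^+$. Hence $0\in E_n$. Moreover $E_0\subset B_{\Lambda n}$, so $\emptyset\ne E_j\subset B_{2\Lambda n}$ for $0\le j\le n$ by Proposition \ref{control} (i). Since $u_0\le0$ on $E_0$, we also have $u_0\le\rho_0$.

From now on the sets $E_j$ are fixed, and we only use that $u_0\le\rho_0$ and $[u_0]_1\le1$. We may assume that $u_0$ is smooth and equal to a nonpositive constant outside a ball. To see this, mollify $\max\{\min\{u_0,k-|x|\},-|u_0|_0\}$ at scale $1/k$, subtract $1/k$, and use Theorem \ref{WP} (i) as $k\to\infty$.

\emph{Step 2: Bounds on the weight.} Take $r$ from Proposition \ref{weight}, and set
\[
\gamma=1/r,\qquad C_1=2\Lambda+N,\qquad\beta=4C_1r.
\]
Below, $C$ depends only on $N$ and $m$. Constant factors are absorbed into $(n+1)^C$. By the choice of $J$,
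\begin{equation}\label{moment}
\int e^{|y|/(2r)}\omega_J(y)\,dy\le\Big(\int e^{|y|/(2r)}\omega(y)\,dy\Big)^J\le(n+1)^C.
\end{equation}
We claim that
\begin{equation}\label{Zb}
Z(x,0)\le(n+1)^Ce^{-\rho_0(x)/\beta},\qquad Z(x,j)\ge(n+1)^{-C}e^{-\rho_j(x)/\beta}.
\end{equation}
It is enough to prove these bounds for $W$. Note that $2\Lambda/\beta\le1/(2r)$. The first bound then follows from \eqref{moment} and $\rho_i\ge\rho_0-\Lambda|i|$.

For the second bound, Proposition \ref{control} (i) gives
\[
V((x,j)-y)\ge e^{-1-|y|/(2r)}e^{-\rho_j(x)/\beta}
\]
whenever the time component of $y$ is nonnegative. By symmetry, these $y$ carry half of $\int e^{-|y|/(2r)}\omega_J$. This integral is at least $(n+1)^{-C}$ by \eqref{moment} and Jensen's inequality.

\emph{Step 3: The induction hypothesis.} Let $\delta=C_2\log(n+1)$, where $C_2$ is large and will be fixed at the end. In particular $\delta>\Lambda+\sqrt{2N}$. Put $a_j=4\delta+j/n$. We prove by induction that
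\begin{equation}\label{ind}
u(x,j)\le a_j\quad\text{whenever}\quad\rho_j(x)\le\delta,\qquad j=0,\dots,n.
\end{equation}
Since $0\in E_n$, this gives $u(0,n)\le4\delta+1$, as required.

For $j=0$, \eqref{ind} follows from $u_0\le\rho_0$. Let $j\ge1$, and assume \eqref{ind} for all smaller indices. By Theorem \ref{WP} (ii), for $s\in\{0,\dots,j-1\}$ and $t\ge s$,
\begin{equation}\label{far}
u(x,t)>a_{j-1}\quad\Longrightarrow\quad\delta\le\rho_s(x)+\sqrt{2N(t-s)}.
\end{equation}

\emph{Step 4: The integral bound.} Choose $\zeta\in C^\infty(\R;[0,1])$ equal to $0$ on $(-\infty,a_{j-1}]$ and to $1$ on $[a_{j-1}+\frac1{4n},\infty)$. If $\zeta(u_0(x))\ne0$, then $\rho_0(x)>4\delta$. So \eqref{Zb} gives
\[
\int\zeta(u_0)^2Z(x,0)\,dx\le(n+1)^Ce^{-2\delta/\beta}\int e^{-\rho_0/(2\beta)}dx\le(n+1)^Ce^{-2\delta/\beta}.
\]

Next suppose that $\zeta(u(x,t))\ne0$ with $0\le t\le j$, and that $S(x',t')\ne0$. Pick $i\in\{0,\dots,j-1\}$ with $t\in[i,i+1]$, and let $s=\min\{i,\lfloor t'\rfloor+1\}$. Then $0\le t-s\le|t-t'|+1$. By Proposition \ref{control} (i), $\rho_s(x')\le R+\Lambda(|t-t'|+2)$. Now \eqref{far} shows that
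\[
\delta\le R+C_1\big(1+|(x,t)-(x',t')|\big).
\]
Since $\iint S\le(n+1)^C$, it follows from \eqref{moment} and Markov's inequality that
\[
\int_0^j\!\!\int\zeta(u)^2\av S\,dx\,dt\le(n+1)^Ce^{-\delta/(2C_1r)}=(n+1)^Ce^{-2\delta/\beta}.
\]

We apply Propositions \ref{energy} and \ref{weight}, noting that $4^{-J}n\le1$. Together with the lower bound in \eqref{Zb} they give
\begin{equation}\label{small}
\int_{\{\rho_j\le\delta+1\}}\big(\zeta(u)^2|Du|^{1+\gamma}\big)(x,j)\,dx\le(n+1)^Ce^{-\delta/\beta}.
\end{equation}

\emph{Step 5: The pointwise bound.} Suppose that $\rho_j(x)\le\delta$ and $u(x,j)>a_j$. Take $x'\in E_j$ with $|x-x'|\le\delta$. As $\rho_{j-1}(x')\le\Lambda$, \eqref{far} gives $u(x',j)\le a_{j-1}$.

For $|z|\le\frac1{4n}$, the segment from $x'+z$ to $x+z$ lies in $\{\rho_j\le\delta+1\}$. Along it $u(\cdot,j)$ crosses the interval $[a_{j-1}+\frac1{4n},a_j-\frac1{4n}]$, which has length $\frac1{2n}$ and on which $\zeta=1$. By Jensen's inequality, for almost every such $z$,
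\[
\int_0^1\big(\zeta(u)^2|Du|^{1+\gamma}\big)\big(x'+z+s(x-x'),j\big)\,ds\ge(2n\delta)^{-1-\gamma}\ge(2n\delta)^{-2}.
\]
Integrating in $z$ and using \eqref{small}, we obtain $e^{\delta/\beta}\le(n+1)^C\delta^2$. The constant $C$ does not depend on $C_2$, $j$ or $n$. For $C_2$ large enough this inequality is false for every $n\ge1$. Hence \eqref{ind} holds for $j$, and the induction is complete.
\end{proof}

\begin{rem}[Optimality]
The functions $\pm\min\{|x_1|,1\}$ are stationary solutions of \eqref{MCF}. Linear functions are fixed by $T_h$, so $T_h^n|x_1|$ increases with $n$ and $T_h^n(-|x_1|)$ decreases with $n$. We have $m(|z_1|)>0$ in Example \ref{ex:med} and $m(-|z_1|)=-\sqrt2$ in Example \ref{ex:KS}. By (S2), for one of the two initial data the error at $x=0$ is at least $\min\{1,c\sqrt h\}$ for all $n\ge1$. So the exponent $1/2$ cannot be improved. We do not know whether the logarithm in \eqref{main} can be removed.
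\end{rem}

\begin{rem}[Fronts]
Let $u_0$ be a truncated signed distance function, and let $e_n=C\sqrt h\log(n+1)$. The theorem gives
\[
\{u(\cdot,nh)\le-e_n\}\subset\{u^n_h\le0\}\subset\{u(\cdot,nh)\le e_n\}.
\]
Thus the computed set lies between the exact evolutions of the inner and outer parallel sets at distance $e_n$. This remains meaningful when the flow fattens.
\end{rem}

Space can be discretized by interpolation, as in \cite{CJ}. Let $\Pi_k$ be piecewise linear nodal interpolation on a triangulation whose simplices have diameter at most $k$.

\begin{cor}
Under the assumptions of Theorem \ref{thm:main},
\[
|u(\cdot,nh)-(\Pi_kT_h)^n\Pi_ku_0|_0\le[u_0]_1\big(C\sqrt h\log(n+1)+(n+1)k\big).
\]
\end{cor}

\begin{proof}
Both $\Pi_k$ and $T_h$ are nonexpansive, and $|\Pi_ku_h^j-u_h^j|_0\le k[u_0]_1$. So each interpolation adds at most $k[u_0]_1$ to the distance from $u_h^j$.
\end{proof}

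In the MBO scheme, $m$ is given by \eqref{median} with $K$ the centered Gaussian law with covariance $2I$. Its tails let neighboring sheets of a level set interact, and a logarithmic factor is really present.

\begin{thm}[Gaussian kernel]\label{thm:MBO}
Assume (A1), and let $u_h^n$ be given by the MBO scheme. There are absolute constants $c,C>0$ such that for all $h>0$ and $n\ge1$:

(a) $|u(\cdot,nh)-u^n_h|_0\le C[u_0]_1\sqrt{h\log(n+1)}$.

(b) If $u_0=\min\{|x_1|,1\}$, then $|u(\cdot,nh)-u^n_h|_0\ge\min\{1,c\sqrt{h\log(n+1)}\}$.
\end{thm}

\begin{proof}
Let $\Phi$ be the standard normal distribution function. For $\ell>0$ put
\[
\Psi_\ell(s,t)=\Phi\Big(\frac{\ell-s}{\sqrt{2t}}\Big)-\Phi\Big(\frac{-\ell-s}{\sqrt{2t}}\Big).
\]
This function solves $\Psi_t=\Psi_{ss}$, is even in $s$, and satisfies $\Psi_s<0$ for $s>0$.

(a) Scale so that $h=1$ and $[u_0]_1=1$, and write $v_j=T_1^ju_0$. Fix $a\in\R$ and let $d(x,t)=\dist(x,\{u(\cdot,t)\ge a\})$, which is lower semicontinuous. For fixed $j\ge0$ and $\Psi=\Psi_\ell$, we claim that
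\[
U(x,t)=\Psi(d(x,j+t),t)
\]
is a viscosity subsolution of the heat equation for $t>0$.

Let $\varphi$ touch $U$ from above at $(x_0,t_0)$, and put $d_0=d(x_0,j+t_0)$. If $d_0=\infty$, then $\varphi$ has a local minimum and the claim is clear. Otherwise let $y_0$ realize the distance. The function $\varphi(y+x_0-y_0,t)-\Psi(d_0,t)$ vanishes at $(y_0,t_0)$, and it is nonnegative at nearby points with $u(y,j+t)\ge a$. By Theorem \ref{WP} (iii),
\[
\varphi_t-\Psi_t(d_0,t_0)\le\Delta\varphi-D^2\varphi\,\nu\cdot\nu\quad\text{at }(x_0,t_0),
\]
for a unit vector $\nu$ with $P_\nu D\varphi=0$. Also $\varphi(\cdot,t_0)$ touches $\Psi(|\cdot-y_0|,t_0)$ from above at $x_0$. If $d_0>0$, this makes $\nu$ parallel to $x_0-y_0$. In either case it gives $D^2\varphi\,\nu\cdot\nu\ge\Psi_{ss}(d_0,t_0)$. Hence $\varphi_t\le\Delta\varphi$, as claimed.

As $t\downarrow0$, the upper limit of $U$ is at most the indicator of the closed set $\{d(\cdot,j)\le\ell\}$. Comparison for the heat equation gives
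\begin{equation}\label{heat}
\Psi_\ell(d(x,j+1),1)\le K\big(\{z:d(x+z,j)\le\ell\}\big).
\end{equation}
Let $\ell_j=C\sqrt{\log(n+1)}+1-j/n$. For a large absolute constant $C$,
\[
\Psi_{\ell_j}(\ell_{j+1},1)\ge\Phi\Big(\frac1{\sqrt2\,n}\Big)-\Phi(-\sqrt2\,\ell_n)>\frac12,\qquad0\le j<n.
\]
We have $v_0\ge a-\ell_0$ on $\{d(\cdot,0)\le\ell_0\}$. By \eqref{heat} and induction, $v_j\ge a-\ell_0$ on $\{d(\cdot,j)\le\ell_j\}$ for all $j\le n$. The choice $a=u(x,n)$ gives $v_n(x)\ge u(x,n)-\ell_0$. The same argument with the sets $\{u\le a\}$ gives the opposite bound.

(b) By scaling and relabeling, it suffices to bound $\ell_0:=(T_1^n|x_1|)(0)$ from below. For $0\le j\le n$, the set $\{T_1^j|x_1|\le\ell_0\}$ is a nonempty slab $\{|x_1|\le\ell_j\}$. For $j<n$ we have $\Psi_{\ell_j}(\ell_{j+1},1)=\frac12$. Hence the numbers $\ell_j$ decrease, and
\[
\ell_j-\ell_{j+1}\ge\Phi\Big(\frac{\ell_j-\ell_{j+1}}{\sqrt2}\Big)-\frac12=\Phi\Big(-\frac{\ell_j+\ell_{j+1}}{\sqrt2}\Big)\ge\Phi(-\sqrt2\,\ell_0).
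\]
Summing over $j$ gives $\ell_0\ge n\Phi(-\sqrt2\,\ell_0)$, which implies $\ell_0\ge c\sqrt{\log(n+1)}$.
\end{proof}

\appendix
\section{A weighted gradient estimate}
We prove Proposition \ref{energy} by approximating the level sets of $u$ with smooth graphs in $\R^{N+1}$, as in \cite{ES}.

\begin{proof}[Proof of Proposition \ref{energy}]
Let $u^\varepsilon$ be as in Theorem \ref{WP} (iv), and put $q=(\varepsilon^2+|Du^\varepsilon|^2)^{1/2}\le1+\varepsilon$. The graphs
\[
\Sigma_t=\{x_{N+1}=u^\varepsilon(x,t)/\varepsilon\}
\]
move by mean curvature. Their unit normal is $\hat\nu=(Du^\varepsilon,-\varepsilon)/q$, and their area element is $q\,dx/\varepsilon$.

Fix a bounded time interval and a large ball $B$. For small $\varepsilon$, $\zeta(u^\varepsilon)$ vanishes near $\partial B$ during this interval. We integrate only over the part of $\Sigma_t$ above $B$, and no boundary terms appear.

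Extend $F$ smoothly from the equator $\{\hat\nu_{N+1}=0\}$ to all of $\Sp^N$, so that it is constant along meridians near the equator. Set
\[
\hat Z=\zeta(\varepsilon x_{N+1})^2Z,\qquad\hat F=\zeta(\varepsilon x_{N+1})^2(F,0),\qquad\Gamma=|\hat F|+|\partial_{\hat\nu}\hat F|.
\]
Let $\nabla$, $\Delta_\Sigma$ and $\II$ be the gradient, Laplacian and second fundamental form of $\Sigma_t$. Let $\hat P$ be the projection onto its tangent space, $\hat D$ the derivative in $\R^{N+1}$, and $\frac d{dt}$ the derivative along the normal motion. The area element decreases along the flow, and by \cite{EH},
\[
\Big(\frac d{dt}-\Delta_\Sigma\Big)q=-|\II|^2q-2\frac{|\nabla q|^2}q,\qquad\Big(\frac d{dt}-\Delta_\Sigma\Big)\hat Z=\hat Z_t-\tr[\hat P\hat D^2\hat Z].
\]
With $\xi=\nabla\log q$, the first identity gives
\[
\Big(\frac d{dt}-\Delta_\Sigma\Big)q^\gamma=-\gamma q^\gamma\big(|\II|^2+(1+\gamma)|\xi|^2\big).
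\]
Consequently,
\begin{equation}\label{A1}
\frac d{dt}\int_{\Sigma_t}q^\gamma\hat Z\le\int_{\Sigma_t}q^\gamma\Big(\hat Z_t-\tr[\hat P\hat D^2\hat Z]+2\gamma|\xi||\nabla\hat Z|-\gamma(|\II|^2+|\xi|^2)\hat Z\Big).
\end{equation}

Next apply the divergence theorem on $\Sigma_t$ to the field $q^\gamma\hat F$, with $\hat F$ evaluated at the normal $\hat\nu$. The mean curvature is at most $\sqrt N|\II|$, and $|\nabla\hat\nu|=|\II|$. Hence
\begin{equation}\label{A2}
0\le\int_{\Sigma_t}q^\gamma\Big(-\tr[\hat P\hat D\hat F]+\gamma|\xi|\Gamma+\sqrt N|\II|\Gamma\Big),
\end{equation}
where $\hat D\hat F$ is taken at fixed $\hat\nu$. We add \eqref{A1} and \eqref{A2} and remove $\xi$ and $\II$ by Young's inequality. Since $\frac\gamma2+\frac N{4\gamma}\le\frac N\gamma$, the result is
\[
\frac d{dt}\int_{\Sigma_t}q^\gamma\hat Z\le\int_{\Sigma_t}q^\gamma\Big(\hat Z_t-\tr\big[\hat P(\hat D^2\hat Z+\hat D\hat F)\big]+2\gamma\frac{|\nabla\hat Z|^2}{\hat Z}+\frac N\gamma\frac{\Gamma^2}{\hat Z}\Big).
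\]
The quotients are read as $0$ where $\hat Z=0$.

Each derivative of $\zeta(\varepsilon x_{N+1})$ carries a factor $\varepsilon$. So the bracket equals $\zeta(u^\varepsilon)^2\hat\Q(x,t,\hat\nu)+O(\varepsilon)$, where $\hat\Q$ is continuous, does not depend on $\varepsilon$, and equals $\Q_\gamma[Z,F]$ on the equator. By uniform continuity, for each $\eta>0$ there is $C_\eta$ such that
\[
\hat\Q\le c_0Z+\Theta+\eta+C_\eta|\hat\nu_{N+1}|
\]
for $x\in B$ and $t$ in the fixed interval. On $\Sigma_t$ we have $|\hat\nu_{N+1}|=\varepsilon/q$. Therefore
\[
I_\varepsilon(t):=\varepsilon\int_{\Sigma_t}q^\gamma\hat Z=\int_B\zeta(u^\varepsilon)^2q^{1+\gamma}Z\,dx
\]
satisfies
\[
I_\varepsilon'\le c_0I_\varepsilon+\int_B\zeta(u^\varepsilon)^2\Theta\,dx+4|B|\eta+C'_\eta\varepsilon,
\]
with $C'_\eta$ independent of $\varepsilon$. Also $I_\varepsilon(0)\le(1+\varepsilon)^2\int\zeta(u_0)^2Z(x,0)\,dx$.

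We apply Gronwall's lemma and let $\varepsilon\to0$ and then $\eta\to0$. For the left side, let $\Xi$ be a primitive of $\zeta^{2/(1+\gamma)}$. Then $I_\varepsilon(t)\ge\int_B|D\Xi(u^\varepsilon)|^{1+\gamma}Z\,dx$. This convex functional of $\Xi(u^\varepsilon)$ is lower semicontinuous under uniform convergence, which gives the stated inequality.
\end{proof}

\end{document}
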